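\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\def\R{\mathbb R}
\def\dv{\operatorname{div}}
\def\BMO{\mathrm{BMO}}
\def\loc{\mathrm{loc}}
\def\E{\mathcal E}
\def\e{\varepsilon}
\def\ls{\lesssim}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{\bf\Large Muckenhoupt densities and the compressible Navier--Stokes equations in $\BMO^{-1}(\R^3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\begin{minipage}{12cm}\small
{\bf Abstract}. We solve the barotropic compressible Navier--Stokes equations in $\R^3$, locally in time, for initial momentum that is small in the Koch--Tataru space $\BMO^{-1}$. The initial density may be any measurable function between two positive constants. The proof does not use a pointwise bound for the density. It shows instead that the Jacobian of the flow at time $t$ satisfies a uniform $A_\infty$ condition on all balls of radius at least $\sqrt t$. For localized data and $\gamma>3/2$ the solution continues for all time, although its initial energy may be infinite.
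\end{minipage}\end{center}

\section{\large Statement of main results}

Fix $\mu>0$ and $\lambda$ with $2\mu+3\lambda\ge0$, and put
$$A=\mu\Delta+(\lambda+\mu)\nabla\dv,\qquad \nu=\lambda+2\mu,\qquad P=a\rho^\gamma\quad(a>0,\ \gamma>1).$$
The density $\rho$ and the velocity $u$ of a barotropic viscous fluid in $\R^3$ obey
\begin{equation}\label{ns}
\begin{cases}
\partial_t\rho+\dv(\rho u)=0;\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla P=Au;\\
(\rho,\rho u)|_{t=0}=(\rho_0,m_0).
\end{cases}
\end{equation}
For incompressible fluids, Koch and Tataru \cite{KT} constructed solutions from small data that are derivatives of BMO functions. This is the natural endpoint of the scale-invariant theory, and it raises the following problem.
\begin{center}
\fbox{Can the compressible system be solved for data in $\BMO^{-1}$?}
\end{center}

The scale-invariant theory of \eqref{ns} began with Danchin \cite{D1}. It now covers
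$$\rho_0-1\in\dot B^{3/p}_{p,1},\qquad u_0\in\dot B^{3/p-1}_{p,1},\qquad p<6;$$
see \cite{D2} for local solutions and \cite{CD,CMZ1} for global ones. For $p\ge6$ the problem is ill-posed in these spaces \cite{CMZ2,IO}. Discontinuous densities were treated by Hoff \cite{H1}, Desjardins \cite{De}, and Danchin and Mucha \cite{DM}, with velocities more regular than scaling requires. The weak solutions of Lions \cite{L} and of Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} need finite energy. To our knowledge, no existence theorem for \eqref{ns} has reached the endpoint, even for $\rho_0\equiv1$.

The obstacle is the density. Let $X$ be the flow of $u$ and $J$ its Jacobian:
$$X(t,y)=y+\int_0^tu(s,X(s,y))\,ds,\qquad J(t,y)=\det\nabla X(t,y)=\frac{\rho_0(y)}{\rho(t,X(t,y))}.$$
Consider a smooth plane-symmetric solution with $m_0=\partial_1f$. Define $\theta$ by $\partial_t\theta=\nu\partial_1u-P-\rho u^2$ and $\theta(0)=f$. Then $\partial_1\theta=\rho u$ and
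$$\nu\log J(t,y)=\theta(t,X(t,y))-f(y)+\int_0^tP(s,X(s,y))\,ds.$$
Thus $f$ itself appears in $\log J$. If $f$ is controlled only in BMO, one should look for a Muckenhoupt bound on $J$ and not for a pointwise one.

For a ball $B$ write $g_B$ for the average of $g$, and $\|g\|_{p,B}=((|g|^p)_B)^{1/p}$. When $B=B(x,r)$ we also write $\|g\|_{p,x,r}$. For $R>0$ set
$$[f]_R=\sup_{x,\ r\le R}\|f-f_{B(x,r)}\|_{1,x,r},\qquad
\|m\|_R^2=\sup_{x,\ r\le R}\frac1{r^3}\int_0^{r^2}\!\!\int_{B(x,r)}|e^{tA}m|^2 .$$
The second quantity is the Koch--Tataru norm at scales up to $R$, written with the Lam\'e semigroup. It satisfies $\|\dv f\|_R\ls[f]_R$ by Lemma \ref{heat}.

We begin with an a priori estimate that does not depend on any smoothness of the data.

\begin{thm}\label{main}
Let $\Lambda\ge1$ and $q\ge20\gamma$. There are $\e_1,C>0$, depending only on $\Lambda,q,\gamma,\mu,\lambda$, with the following property. Let $\rho_0-1,m_0\in C_c^\infty(\R^3)$ and $0<\e\le\e_1$, and suppose that
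$$\Lambda^{-1}\le\rho_0\le\Lambda,\qquad \|m_0\|_R\le\e,\qquad aR^2\le\e^2 .$$
Then the strong solution of \eqref{ns} exists on $[0,R^2]$. For $0<t\le R^2$ and every ball $B$ of radius at least $\sqrt t$,
\begin{equation}\label{jac}
\|J(t)\|_{q,B}\le3,\qquad\|J(t)^{-1}\|_{q,B}\le3 .
\end{equation}
For every ball $B$ of radius $\sqrt t$,
\begin{equation}\label{est}
\begin{cases}
\|\rho(t)\|_{q,B}+\|\rho(t)^{-1}\|_{q,B}\le C;\\[2pt]
\displaystyle\sqrt t\,\|u(t)\|_{6,B}+t\|\nabla u(t)\|_{2,B}+\Big(\frac1{|B|}\int_0^t\!\!\int_B\rho|u|^2\Big)^{1/2}\le C\e .
\end{cases}
\end{equation}
\end{thm}

By Jensen's inequality, \eqref{jac} gives $J_B\exp(-(\log J)_B)\le9$. This is the $A_\infty$ condition on the balls in question.

We call $(\rho,u)$ a weak solution on $[0,T]$ if $\rho\ge0$, if $\rho^\gamma$, $u$ and $\rho|u|^2$ belong to $L^1_\loc([0,T]\times\R^3)$, and if \eqref{ns}, including its initial conditions, holds against test functions in $C_c^\infty([0,T)\times\R^3)$. The next theorem answers the boxed question.

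\begin{thm}\label{exist}
Let $\Lambda,q$ be as above. There is $\e_2=\e_2(\Lambda,q,\gamma,\mu,\lambda)>0$ with the following property. Let $\rho_0$ be measurable, let $f\in L^1_\loc(\R^3;\R^{3\times3})$ and $0<\e\le\e_2$, and suppose that
$$\Lambda^{-1}\le\rho_0\le\Lambda,\qquad m_0=\dv f,\qquad[f]_R\le\e,\qquad aR^2\le\e^2 .$$
Then \eqref{ns} has a weak solution on $[0,R^2]$ that satisfies \eqref{est}.

If moreover $\gamma>3/2$, $\rho_0-1\in L^2$ and $f$ has compact support, then the solution can be chosen to extend to a weak solution on $[0,\infty)$.
\end{thm}

We make three comments. First, the density is not assumed to be continuous, close to a constant, or convergent at infinity. If $\|f\|_{\BMO}\le\e_2$, the life span is at least $\e_2^2/a$.

Second, no smallness is needed when $[f]_R\to0$ as $R\to0$. This covers every $u_0\in L^3$ with an arbitrary $\rho_0$ as above. For $\rho_0\equiv1$ it covers every $u_0\in\dot B^{3/p-1}_{p,1}$ with $p<\infty$. There is no conflict with \cite{CMZ2,IO}, since we make no claim about Besov norms of the solution.

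Third, these are existence results. We do not prove uniqueness, and after time $R^2$ the continuation is only a weak solution of finite energy.

The argument is modelled on that of Jiang, Li and Xiao \cite{JLX} for flows on the line whose velocity has its derivative in BMO. They write the logarithm of the Jacobian as an integral along trajectories. When it is small in BMO, the Jacobian is a weight with a controlled $A_\infty$ constant. That constant in turn controls the integral, and a continuity argument removes all dependence on the Lipschitz norm. We run the same loop, with the weight acting as the coefficient $\rho$ of the momentum equation. Weighted bounds for $\rho$ give a Carleson estimate for $u$. The Carleson estimate makes $\log J$ exponentially integrable, and this improves the bounds for $\rho$.

On the line, the loop is closed by a composition theorem for BMO. No such theorem applies here, because our flow is not known to be quasiconformal. We freeze each trajectory at its starting point instead. The error is quadratic in $u$, so the Carleson estimate controls it.

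Other borrowed ingredients are Hoff's energy functional and effective flux \cite{H1}, the transport identity for $\nu\log\rho+\Delta^{-1}\dv(\rho u)$ from \cite{L,De}, the main bilinear estimate of \cite{KT}, and Lions' compactness argument \cite{L}. The estimate of the momentum in a negative norm is related to the uniqueness proofs in \cite{H2,DM}.

Section \ref{s2} collects the linear tools. Section \ref{s3} contains the three estimates that form the loop, and Section \ref{s4} proves the theorems.

\medskip\noindent{\bf Notation}. {\it The constants in $\ls$ and $\approx$, and the constants $c,C$, depend only on $\Lambda,q,\gamma,\mu,\lambda$ unless stated otherwise. We write $m=\rho u$, $D_t=\partial_t+u\cdot\nabla$, $\dot u=D_tu$, and $\varphi_r=r^{-3}\varphi(\cdot/r)$.}

\section{\large Weights, mean oscillation and the Lam\'e operator}\label{s2}

We localize with the weights $\omega=\omega_{x_0,L}=e^{-|\cdot-x_0|/L}$. They satisfy $|\nabla\omega|\le\omega/L$ and
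\begin{equation}\label{wt}
\begin{cases}
\int\omega g\approx\int\omega(y)\|g\|_{1,y,r}\,dy&\text{if } g\ge0,\ r\le2L;\\
(r^{-3}e^{-|\cdot|/r})*\omega\ls\omega&\text{if } r\le L/2.
\end{cases}
\end{equation}
The first relation turns an estimate on balls of a fixed radius into a weighted estimate. We call this \emph{summing over balls}.

\begin{lem}\label{jn}
Let $B$ be a ball of radius $r$, and put $r_k=2^{-k}r$. Suppose that one of the following holds.

{\rm(i)} $\|g\|_{\BMO}+\|g\|_{1,B}\le\delta$.

{\rm(ii)} $g=\sum_{k\ge0}\beta_k$, where $0\le\beta_k(x)\ls\beta_k(y)$ for $|x-y|\le2r_k$, and $\sum_{j\ge k}\|\beta_j\|_{1,x,r_k}\le\delta$ for all $x$ and $k$.

\noindent Then $\|e^{c|g|/\delta}\|_{1,B}\le C$.
\end{lem}
\begin{proof}
Case (i) is the John--Nirenberg inequality \cite{S}. In case (ii), cover $B$ by boundedly many cubes of side $r$. On each dyadic subcube of side $r_k$, replace $\beta_k$ by its average. The new sum is comparable to $g$, and its mean and its dyadic BMO norm are $\ls\delta$. The dyadic John--Nirenberg inequality finishes the proof.
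\end{proof}

If $H_s$ is the heat kernel, the kernel of $e^{tA}$ is $H_{\mu t}I+\int_{\mu t}^{\nu t}\nabla^2H_s\,ds$. So it obeys Gaussian bounds, and so do its derivatives. Its symbol has norm at most $e^{-\mu t|\xi|^2}$. Part (ii) of the next lemma is a weighted form of an estimate in \cite{KT}.

\begin{lem}\label{heat}
Let $L\ge2\sqrt\tau$ and $\omega=\omega_{x_0,L}$.

{\rm(i)} We have $\int_0^\tau\!\int\omega|e^{tA}\dv f|^2\ls\int\omega|f|^2$. Consequently $\|\dv f\|_R\ls[f]_R$.

{\rm(ii)} Let $M$ be a bounded matrix field with $\int_0^t\int_{B(x,\sqrt t)}|M|\le\delta t^{3/2}$ for all $x$ and all $t\le\tau$. Put $G(t)=\int_0^tM\,ds$. Then
$$\int_0^\tau\!\!\int\omega|e^{tA/2}\dv G(t)|^2\ls\delta\int_0^\tau\!\!\int\omega|M| .$$
\end{lem}
\begin{proof}
We first take compactly supported $f$ and $M$ and omit the weight. Then (i) is Plancherel's theorem. For (ii), differentiate $\langle G(t),(e^{\mu t\Delta}-e^{\mu\tau\Delta})G(t)\rangle$, which vanishes at $t=0$ and at $t=\tau$. This gives
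$$\mu\int_0^\tau\|\nabla e^{\mu t\Delta/2}G(t)\|_2^2\,dt=2\int_0^\tau\langle M(t),(e^{\mu t\Delta}-e^{\mu\tau\Delta})G(t)\rangle\,dt .$$
The hypothesis implies $|e^{\mu s\Delta}G(t)|\ls\delta$ for $t\le s\le\tau$. So the right side is $\ls\delta\|M\|_{L^1}$. By Plancherel's theorem, the left side dominates the integral in (ii).

In general, split $f$ or $M$ into pieces $f_j$ or $M_j$ supported in the cubes $Q_j$, $j\in\mathbb Z^3$, of a grid of side $L$. Let $z_j$ be the corresponding part of the function to be estimated. Put $N_j=\|f_j\|_2^2$ in case (i) and $N_j=\delta\|M_j\|_{L^1}$ in case (ii). We claim that
$$\|z_j\|^2_{L^2((0,\tau)\times Q_i)}\ls e^{-c|i-j|^2}N_j .$$
For $|i-j|\le10$ this is the unweighted bound. Otherwise, on $Q_i$, the Gaussian bound shows that $|z_j|$ is $\ls L^{-4}e^{-c|i-j|^2}$ times the $L^1$ norm of the piece. The square of that norm is $\ls L^3N_j$, and the claim follows. Summing with Minkowski's and Cauchy's inequalities gives the weighted bounds.

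For the last assertion of (i), apply the first to $f-f_{B(x,r)}$ with $\tau=r^2$ and $\omega=\omega_{x,2r}$. By the John--Nirenberg inequality, $\int\omega|f-f_{B(x,r)}|^2\ls r^3[f]_R^2$.
\end{proof}

We shall use the interior $L^p$ estimate for $A$, combined with the Sobolev inequality. If $Aw=H+\nabla p$ in $2B$ and $B$ has radius $r$, then
\begin{equation}\label{ell}
\|\nabla w\|_{5,B}\ls\|\nabla w\|_{2,2B}+r\|H\|_{15/8,2B}+\|p\|_{5,2B}.
\end{equation}
It will be paired with two cases of H\"older's inequality:
\begin{equation}\label{hol}
\|\sqrt\rho\,g\|_{15/8,B}\le\|\rho\|_{15,B}^{1/2}\|g\|_{2,B},\qquad\|g\|_{3,B}\le\|g\|_{2,B}^{4/9}\|g\|_{5,B}^{5/9}.
\end{equation}

Finally we recall local existence of strong solutions, together with the continuation criterion of Huang, Li and Xin \cite{HLX}.

\begin{prop}\label{strong}
Let $\rho_0-1,m_0\in C_c^\infty(\R^3)$ with $\rho_0>0$. Then \eqref{ns} has a unique maximal strong solution on some interval $[0,T^*)$. For every $T<T^*$ it satisfies $\inf_{[0,T]\times\R^3}\rho>0$ and
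$$\rho-1\in C([0,T];H^1\cap W^{1,6}),\quad u\in C([0,T];H^2)\cap L^2(0,T;W^{2,6}),\quad\partial_tu\in L^2(0,T;H^1).$$
If $T^*<\infty$, then $\|\rho\|_{L^\infty((0,T^*)\times\R^3)}+\|\sqrt\rho\,u\|_{L^6((0,T^*)\times\R^3)}=\infty$.
\end{prop}

\section{\large A priori estimates for the velocity and the flow}\label{s3}

The change of variables $(\rho,u)\mapsto(\rho(R^2t,Rx),Ru(R^2t,Rx))$ replaces $a$ by $aR^2$. We may therefore take $R=1$.

Throughout this section, $(\rho,u)$ is a strong solution with $\Lambda^{-1}\le\rho_0\le\Lambda$, and $T\le1$, $T<T^*$. We fix
$$D=16\cdot3^{q+1}\Lambda^q,\qquad a\le\e^2,\qquad0<\e\le\eta\le\eta_0,$$
where $\eta_0$ is a sufficiently small constant. We assume that, for all $x\in\R^3$ and $0<t\le T$, with $r=\sqrt t$,
\begin{equation}\label{H}
\begin{cases}
\|\rho(t)^q+\rho(t)^{-q}\|_{1,x,r}\le2D;\\
r\|u(t)\|_{2,x,r}+r^2\|\nabla u(t)\|_{2,x,r}\le\eta;\\
\int_0^t\int_{B(x,r)}\rho|u|^2\le\eta^2r^3 .
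\end{cases}
\end{equation}
By covering, $\|\rho(t)^{\pm1}\|_{q,B}\ls1$ and $\|P(t)\|_{20,B}\ls a$ on every ball of radius at least $\sqrt t$. These bounds will be used without comment. No implicit constant depends on $\e$, $\eta$, $T$ or the solution.

Define
$$\E(\tau,\omega)=\int_0^\tau\!\!\int\omega\rho|u|^2,\qquad
\alpha(x,r)^2=\frac1{r^3}\int_{r^2/16}^{r^2}\int\omega_{x,r}\,\rho|u|^2+\e^4r^4\qquad(\tau,r^2\le T).$$
Then $\alpha\ls\eta$ and $\alpha(x,r)\le e^{|x-y|/r}\alpha(y,r)$. Let $\omega=\omega_{x_0,L}$ with $L\ge2\sqrt\tau$. Fubini's theorem, \eqref{wt} and \eqref{H} give
\begin{equation}\label{pack}
\begin{split}
\int_0^\tau\!\!\int\omega(x)\alpha(x,\sqrt t)^2\,\frac{dx\,dt}t+\sum_{k\ge0}\int\omega(x)\alpha(x,2^{-k}\sqrt\tau)^2\,dx&\\
\ls\E(\tau,\omega)+\e^4\tau^2L^3&\ls\eta^2L^3 .
\end{split}
\end{equation}

The first estimate says that $\alpha$ controls the solution linearly at its own scale.

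\begin{prop}\label{reg}
Let $r^2\le T$, $B=B(x,2r)$, $I=[r^2/4,r^2]$ and $\alpha=\alpha(x,r)$. Then
\begin{gather}
\sup_I\big(r\|u\|_{6,B}+r^2\|\nabla u\|_{2,B}\big)\ls\alpha,\label{r1}\\
\int_I\big(r^2\|\nabla u\|_{5,B}^2+r^4\|\sqrt\rho\,\dot u\|_{2,B}^2\big)\,dt\ls\alpha^2,\label{r2}\\
\int_I\big(\|u\|_{L^\infty(B)}^2+r^{4/5}[u]_{C^{2/5}(B)}^2\big)\,dt\ls\alpha^2 .\label{r3}
\end{gather}
Moreover, for every $x$,
\begin{equation}\label{r4}
\int_0^T\|u\|_{L^\infty(B(x,2))}\,dt\ls\eta .
\end{equation}
\end{prop}
\begin{proof}
Rescale so that $r=1$. The pressure constant becomes $\kappa=ar^2$. Let $\omega=\omega_{x,1}$ and
$$E_0=\int\omega\rho|u|^2,\qquad E_1=\int\omega|\nabla u|^2,\qquad E_2=\int\omega\rho|\dot u|^2 .$$
Then $\int_{1/16}^1E_0\,dt+\kappa^2\le\alpha^2$. We work at times in $[1/16,1]$, where $\|u\|_{H^1(B')}\ls\eta$ on every unit ball $B'$. Write the momentum equation as
$$\rho\dot u=\dv\sigma,\qquad\sigma=\mu\nabla u+((\lambda+\mu)\dv u-P)I .$$

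\noindent{\bf Step 1 - the energy}. Testing with $\omega u$ gives
$$E_0'+\mu E_1\ls\int\omega(|u|^2+\rho|u|^3+P^2).$$
On a unit ball $B'$ we have $\|u\|_{1,B'}\ls\|\sqrt\rho\,u\|_{2,B'}$. Hence, for every $\delta>0$,
\begin{equation}\label{poin}
\|u\|_{2,B'}^2\le\delta\|\nabla u\|_{2,B'}^2+C_\delta\|\sqrt\rho\,u\|_{2,B'}^2 .
\end{equation}
Also $\int_{B'}\rho|u|^3\ls\|u\|_{H^1(B')}^3\ls\eta\|u\|_{H^1(B')}^2$. Summing over balls gives $E_0'+cE_1\ls E_0+\kappa^2$. With a cutoff in time we obtain
\begin{equation}\label{e0}
\sup_{[1/8,1]}E_0+\int_{1/8}^1E_1\,dt\ls\alpha^2 .
\end{equation}

\noindent{\bf Step 2 - the material derivative}. Put
$$W=\tfrac12\big(\mu|\nabla u|^2+(\lambda+\mu)(\dv u)^2\big)-P\dv u .$$
We have $\nabla\dot u=D_t\nabla u+(\nabla u)^2$ and $D_tP=-\gamma P\dv u$. So testing with $\omega\dot u$ gives
$$E_2+\frac d{dt}\int\omega W=\int W\dv(\omega u)+\int\omega\big(\gamma P(\dv u)^2-\sigma:(\nabla u)^2\big)-\int\sigma:(\dot u\otimes\nabla\omega).$$
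The right side is $\ls\int\omega(g^3+g|\dot u|)$, where $g=|\nabla u|+|u|+P$.

On a unit ball, $\|g\|_{2,B'}\ls1$ and $\int_{B'}g^2/\rho\ls\|g\|_{3,B'}^2$. By \eqref{hol} and Young's inequality,
$$\int_{B'}(g^3+g|\dot u|)\le\delta\big(\|g\|_{5,B'}^2+\|\sqrt\rho\,\dot u\|_{2,B'}^2\big)+C_\delta\|g\|_{2,B'}^2 .$$
Since $Au=\rho\dot u+\nabla P$, \eqref{ell} and \eqref{hol} give
\begin{equation}\label{g5}
\|g\|_{5,B'}\ls\|\sqrt\rho\,\dot u\|_{2,2B'}+\|u\|_{H^1(2B')}+\kappa .
\end{equation}
Choose $\delta$ small and sum over balls. Then
$$\frac d{dt}\int\omega W+\tfrac12E_2\ls E_0+E_1+\kappa^2,\qquad\text{and}\qquad\int\omega W+C\kappa^2\approx E_1+\kappa^2 .$$
A second cutoff in time and \eqref{e0} give $\sup_{[1/4,1]}E_1+\int_{1/4}^1E_2\,dt\ls\alpha^2$. Now \eqref{r1}--\eqref{r3} follow from \eqref{poin}, \eqref{g5} and the Sobolev embeddings.

\smallskip
\noindent{\bf Step 3 - large balls}. Return to the original scale. The Gagliardo--Nirenberg inequality reads
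$$\|u\|_{L^\infty(B)}\ls\|u\|_{6,B}^{4/9}\big(\|u\|_{6,B}+r\|\nabla u\|_{5,B}\big)^{5/9}.$$
It gives $\int_I\|u\|_{L^\infty(B)}^p\,dt\ls\eta^pr^{2-p}$ with $p=18/5$. Cover $B(x,2)$ by $Cr^{-3}$ balls of radius $2r$ and apply H\"older's inequality in time. The result is
$$\int_I\|u\|_{L^\infty(B(x,2))}\,dt\ls\eta r^{1-3/p}=\eta r^{1/6}.$$
Summing over $r=2^{-k}\sqrt T$ proves \eqref{r4}.
\end{proof}

The second estimate bounds the kinetic energy by the data.

\begin{prop}\label{kin}
Let $\tau\le T$, $L\ge2\sqrt\tau$ and $\omega=\omega_{x_0,L}$. Then
$$\E(\tau,\omega)\ls\int_0^\tau\!\!\int\omega|e^{tA}m_0|^2+\e^2\tau L^3 .$$
\end{prop}
\begin{proof}
\noindent{\bf Step 1 - a decomposition}. Let $M=\rho u\otimes u+PI$ and $G(t)=\int_0^tM\,ds$. Define
$$v(t)=e^{tA}(m_0-\dv G(t)),\qquad h(t)=\int_0^te^{sA}\dv M(t)\,ds,\qquad w(t)=\int_0^t(u-v+h)\,ds .$$
Then $Ah=e^{tA}\dv M-\dv M$ and $\partial_tv=Av-e^{tA}\dv M$. Since $\partial_tm=Au-\dv M$, it follows that $\partial_t(m-v)=A(u-v+h)$. Hence $m-v=Aw$. Substituting $u=\partial_tw+v-h$ gives
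\begin{equation}\label{weq}
\rho\,\partial_tw-Aw=g:=(1-\rho)v+\rho h,\qquad w(0)=0 .
\end{equation}
By Proposition \ref{strong}, $w$ is Lipschitz in time with values in $H^2$.

\smallskip
\noindent{\bf Step 2 - the remainder}. Let $Q=\int\omega(\mu|\nabla w|^2+(\lambda+\mu)(\dv w)^2)$. Testing \eqref{weq} with $\omega\partial_tw$ gives
$$\int\omega\rho|\partial_tw|^2+Q'\ls\int\omega\frac{|g|^2}\rho+\frac1{L^2}\int\omega\frac{|\nabla w|^2}\rho .$$
Let $B$ be a ball of radius $L$. Apply \eqref{hol}, and then \eqref{ell} with $H=\rho\partial_tw-g$. For every $\delta>0$,
$$\Big\|\frac{|\nabla w|^2}\rho\Big\|_{1,B}\ls\|\nabla w\|_{3,B}^2\le\delta L^2\Big(\|\sqrt\rho\,\partial_tw\|_{2,2B}^2+\Big\|\frac g{\sqrt\rho}\Big\|_{2,2B}^2\Big)+C_\delta\|\nabla w\|_{2,2B}^2 .$$
Sum over balls and choose $\delta$ small. Then
$$\tfrac12\int\omega\rho|\partial_tw|^2+Q'\ls\int\omega\frac{|g|^2}{\rho}+L^{-2}Q .$$
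As $\tau\le L^2$, Gronwall's inequality bounds $\int_0^\tau\!\int\omega\rho|\partial_tw|^2$ by $C\int_0^\tau\!\int\omega|g|^2/\rho$. Therefore
\begin{equation}\label{vh}
\E(\tau,\omega)\ls\int_0^\tau\!\!\int\omega\big((\rho+\rho^{-1})|v|^2+\rho|h|^2\big).
\end{equation}

\noindent{\bf Step 3 - the term $v$}. Write $v=e^{tA/2}\tilde v$ with $\tilde v=e^{tA/2}(m_0-\dv G(t))$. Then $|v|^2\ls\Gamma_t*|\tilde v|^2$ for a Gaussian $\Gamma_t$ of width comparable to $\sqrt t$. By \eqref{H}, $\Gamma_t*(\omega\rho^{\pm1})\ls\omega$. So the contribution of $v$ to \eqref{vh} is $\ls\int_0^\tau\!\int\omega|\tilde v|^2$.

By \eqref{H}, Lemma \ref{heat}(ii) applies to $M$ with $\delta\ls\eta^2$. Thus this contribution is
$$\ls\int_0^\tau\!\!\int\omega|e^{tA}m_0|^2+\eta^2\big(\E(\tau,\omega)+\e^2\tau L^3\big).$$

\noindent{\bf Step 4 - the term $h$}. Let $r=\sqrt t$. The kernel of the map $M(t)\mapsto h(t)$ is $\ls|x|^{-2}e^{-c|x|^2/r^2}$, which is locally in $L^{6/5}$. Young's inequality on cubes of side $r$ gives
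$$\|h\|_{3,x,r}\ls r\int r^{-3}e^{-|x-y|/r}\|M\|_{2,y,r}\,dy .$$
By \eqref{r1},
$$\|M\|_{2,y,r}\ls\|u\|_{6,y,r}^2+\e^2\ls\eta r^{-2}\alpha(y,r)+\e^2 .$$
Since $\|\rho|h|^2\|_{1,x,r}\ls\|h\|_{3,x,r}^2$, we obtain from \eqref{wt} that
$$\int\omega\rho|h|^2\ls\frac{\eta^2}t\int\omega(y)\alpha(y,\sqrt t)^2\,dy+\e^4tL^3 .$$
By \eqref{pack}, the contribution of $h$ to \eqref{vh} is $\ls\eta^2\E(\tau,\omega)+\e^4\tau^2L^3$. For small $\eta_0$ the terms $\eta^2\E(\tau,\omega)$ in Steps 3 and 4 can be absorbed.
\end{proof}

We now turn to the flow. Let $F=\nu\dv u-P$ be the effective flux, and put
$$Y(t,y)=-\int_0^tF(s,X(s,y))\,ds,\qquad Z(t,y)=\int_0^tP(s,X(s,y))\,ds .$$
Since $\log J$ is the integral of $\dv u$ along the flow,
\begin{equation}\label{logJ}
\nu\log J=Z-Y .
\end{equation}

\begin{prop}\label{flow}
For $0<t_0\le t\le T$ and all $x,y\in\R^3$,
\begin{gather}
|X(t,y)-y|\le\sqrt t,\label{f1}\\
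\|e^{c|Y(t)|/\eta}\|_{1,x,\sqrt t}\le C,\label{f2}\\
\int\omega|Y(t)|\ls\E(t,\omega)^{1/2}+t\qquad\text{for }\omega=\omega_{x,2},\label{f3}\\
|Y(t,y)-Y(t_0,y)|\ls1+\log(t/t_0).\label{f4}
\end{gather}
\end{prop}
\begin{proof}
Put $r_k=2^{-k}\sqrt t$, $I_k=[r_{k+1}^2,r_k^2]$ and $\alpha_k=\alpha_k(y)=\alpha(y,r_k)$.

\smallskip
\noindent{\bf Step 1 - trajectories}. While the trajectory of $y$ stays in $B(y,r_j)$ during $I_j$, it travels a distance $\ls r_j\alpha_j\ls\eta r_j$ in that interval, by \eqref{r3}. Since $u$ is bounded, it does stay there for all large $j$. Downward induction and continuity show that it stays there for all $j$, and that
\begin{equation}\label{disp}
|X(s,y)-y|\ls\sum_{j\ge k}r_j\alpha_j\ls\eta r_k\qquad(s\le r_k^2).
\end{equation}
This proves \eqref{f1}.

\smallskip
\noindent{\bf Step 2 - a local identity for the flux}. Fix a radial $\varphi\in C_c^\infty(B(0,1))$ with $\varphi\ge0$ and $\int\varphi=1$. Let $\Gamma$ be the fundamental solution of $\Delta$, and set
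$$N(s)=\Gamma-\Gamma*\varphi_{\sqrt s},\qquad K=\nabla N .$$
By Newton's theorem, $N(s)$ is supported in $B(0,\sqrt s)$. Moreover
$$|K|\ls|x|^{-2},\qquad|\nabla K|\ls|x|^{-3},\qquad\partial_sN=\psi_{\sqrt s}$$
for a fixed smooth $\psi$ supported in the unit ball.

The momentum equation gives $\Delta F=\dv(\rho\dot u)$. Hence $F-\varphi_{\sqrt s}*F=K*(\rho\dot u)$, where the convolution includes the scalar product. Let $\theta=K*m$. Using $\partial_sm=\rho\dot u-\partial_j(u_jm)$, we find
$$D_s\theta=\dv(\psi_{\sqrt s}*m)+F-\varphi_{\sqrt s}*F+\mathcal C,$$
where
$$\mathcal C(s,x)=\int\big(u_j(s,x)-u_j(s,z)\big)\,\partial_jK(s,x-z)\cdot m(s,z)\,dz .$$
We have $|\theta(s)|\ls\sqrt s\,\|m(s)\|_\infty\to0$ as $s\to0$. Integrating along the flow therefore yields
\begin{equation}\label{Y}
Y(t,y)=-\theta(t,X(t,y))+\int_0^t\big(\mathcal C+\varphi_{\sqrt s}*P-\dv b\big)(s,X(s,y))\,ds,
\end{equation}
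where $b(s)=\nu\varphi_{\sqrt s}*u-\psi_{\sqrt s}*m$.

\smallskip
\noindent{\bf Step 3 - freezing the trajectory}. Let $s\in I_k$ and $x\in B(y,r_k)$, and put $B=B(y,2r_k)$. By \eqref{r1},
\begin{equation}\label{um}
\|u(s)\|_{4,B}+\|m(s)\|_{4,B}\ls\alpha_k/r_k .
\end{equation}
Since $|z|^{-2}$ is locally in $L^{4/3}$, this gives
$$|\theta(s,x)|\ls\alpha_k,\qquad|\dv b(s,x)|\ls r_k^{-2}\alpha_k,\qquad|\nabla\dv b(s,x)|\ls r_k^{-3}\alpha_k .$$
Also $\varphi_{\sqrt s}*P\ls\e^2$. Since $|z|^{-13/5}$ is locally in $L^{8/7}$ and $\|\rho(s)\|_{8,B}\ls1$,
$$|\mathcal C(s,x)|\ls r_k^{2/5}[u]_{C^{2/5}(B)}\|u\|_{L^\infty(B)} .$$
By \eqref{r3}, the integral of $|\mathcal C|$ along the trajectory over $I_k$ is $\ls\alpha_k^2$. These bounds, inserted in \eqref{Y} at times $t$ and $t_0$, prove \eqref{f4}.

Next, \eqref{disp} and Cauchy's inequality give
$$\int_0^t|\dv b(s,X(s,y))-\dv b(s,y)|\,ds\ls\sum_{k\ge0}\alpha_k\sum_{j\ge k}2^{k-j}\alpha_j\ls\sum_{k\ge0}\alpha_k^2 .$$
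Define $V(t,y)=\int_0^t\dv b(s,y)\,ds$ and $S(y)=\sum_{k\ge0}\alpha_k(y)^2$. We have shown that
\begin{equation}\label{YV}
|Y(t,y)+V(t,y)|\ls\alpha_0(y)+S(y)+\e^2t .
\end{equation}

\noindent{\bf Step 4 - mean oscillation}. Fix a ball $B(x,\ell)$ and let $\tau=\min\{t,\ell^2\}$. The integrals $\int_0^\infty|\xi|^2|\hat\varphi(\sqrt s\,\xi)|^2\,ds$ are bounded uniformly in $\xi$, and the same holds for $\psi$. By Plancherel's theorem, Cauchy's inequality, the supports of the kernels and \eqref{um},
\begin{equation}\label{V}
\int_{B(x,\ell)}|V(\tau)|^2\ls\int_0^\tau\!\!\int_{B(x,2\ell)}(|u|^2+|m|^2)\ls\int_0^\tau\!\!\int_{B(x,3\ell)}\alpha(y,\sqrt s)^2\,\frac{dy\,ds}s .
\end{equation}
By \eqref{pack}, this is $\ls\eta^2\ell^3$. If $\tau<t$, then
$$|\nabla(V(t)-V(\tau))|\ls\int_{\ell^2}^t\eta s^{-3/2}\,ds\ls\eta/\ell .$$
Hence $\|V(t)\|_{\BMO}+\|V(t)\|_{2,x,\sqrt t}\ls\eta$, and Lemma \ref{jn}(i) applies to $V(t)$.

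By \eqref{pack} with $\tau=r_k^2$ and $L=2r_k$, Lemma \ref{jn}(ii) applies to $S$ with $\delta\ls\eta^2$. Together with \eqref{YV}, this proves \eqref{f2}.

Finally, sum \eqref{V} over balls of radius $\ell=1$, and use \eqref{pack} with $\omega=\omega_{x,2}$. This gives
$$\int\omega\big(|V(t)|^2+\alpha_0^2+S\big)\ls\E(t,\omega)+t^2\ls1 .$$
Now \eqref{f3} follows from \eqref{YV} and Cauchy's inequality.
\end{proof}

\section{\large Proofs of the theorems}\label{s4}

\begin{proof}[Proof of Theorem \ref{main}]
We take $R=1$. We first assume \eqref{H} on $(0,T]$ and improve it.

\smallskip
\noindent{\bf Step 1 - improving the velocity bounds}. Apply Proposition \ref{kin} with $\tau=r^2$ and $L=2r$. Since $\|m_0\|_1\le\e$, we get $\E(r^2,\omega_{x,2r})\ls\e^2r^3$. Hence $\alpha(x,r)\ls\e$. By \eqref{r1}, the second line of \eqref{est} holds on $(0,T]$. In particular, the last two lines of \eqref{H} hold with $C_1\e$ in place of $\eta$, where $C_1\ge1$ does not depend on $\eta$.

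\smallskip
\noindent{\bf Step 2 - improving the density bounds}. Let $p=2\gamma(q+1)/\nu$. By \eqref{f2} and Jensen's inequality,
$$\|e^{p|Y(s)|}\|_{1,x,\sqrt s}\le C^{p\eta/c}\le2$$
if $\eta_0$ is small. Averaging in $x$ gives
\begin{equation}\label{16}
\|e^{p|Y(s)|}\|_{1,B}\le16\qquad\text{for every ball $B$ of radius at least }\sqrt s .
\end{equation}
By \eqref{logJ}, $\partial_tZ=a(\rho_0/J)^\gamma\le a\Lambda^\gamma e^{\gamma(Y-Z)/\nu}$. We may assume that $\gamma a\Lambda^\gamma\le\nu$. Then
$$1\le e^{Z/\nu}\le e^{\gamma Z/\nu}\le1+\int_0^te^{\gamma|Y(s)|/\nu}\,ds,$$
and so
$$J(t)^{\pm1}\le e^{|Y(t)|/\nu}\Big(1+\int_0^te^{\gamma|Y(s)|/\nu}\,ds\Big).$$
Let $B$ have radius at least $\sqrt t$, and put $n=2(q+1)\ge42$. By \eqref{16} and the inequalities of H\"older and Minkowski,
$$\|J(t)^{\pm1}\|_{q+1,B}\le16^{1/n}(1+16^{1/n})\le3 .$$
This gives \eqref{jac} on $(0,T]$.

By \eqref{f1}, the preimage of $B(x,\sqrt t)$ under $X(t)$ lies in $B(x,2\sqrt t)$. Changing variables,
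$$\int_{B(x,\sqrt t)}\rho(t)^{\pm q}\le\Lambda^q\int_{B(x,2\sqrt t)}J(t)^{1\mp q}\le8\cdot3^{q+1}\Lambda^q\,|B(x,\sqrt t)| .$$
So the first line of \eqref{H} holds with $D$ in place of $2D$.

\smallskip
\noindent{\bf Step 3 - closing the loop}. Put $\e_1=\eta_0/(2C_1)$ and $\eta=2C_1\e$. By Proposition \ref{strong}, the suprema in $x$ of the left sides of \eqref{H} are continuous in $t>0$, and \eqref{H} holds for small $T$. Steps 1 and 2 improve each bound by a fixed factor. By continuity, \eqref{H}, \eqref{jac} and \eqref{est} hold for every $T\le1$ with $T<T^*$.

Suppose that $T^*\le1$, and fix $t_0\in(0,T^*)$. In the rest of this step, constants may depend on the solution and on $t_0$. Since $Z$ increases in time, \eqref{logJ} and \eqref{f4} show that $\rho$ is bounded on $[t_0,T^*)\times\R^3$.

The usual energy inequality gives $\sqrt\rho\,u\in L^\infty(0,T^*;L^2)$ and $\nabla u\in L^2(0,T^*;L^2)$. By \eqref{poin} on unit balls, $u\in L^2(t_0,T^*;H^1)$. Also
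$$\|u\|_{L^6}^6\ls\sup_x\|u\|_{H^1(B(x,1))}^4\,\|u\|_{H^1}^2,$$
and the supremum is bounded on $[t_0,T^*)$ by \eqref{H}. Hence $\sqrt\rho\,u\in L^6((0,T^*)\times\R^3)$. This contradicts Proposition \ref{strong}. So $T^*>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Again we take $R=1$.

\smallskip
\noindent{\bf Step 1 - approximation}. Let $\varphi$ be as above. Let $\chi_n=\chi(\cdot/n)$, where $\chi\in C_c^\infty$, $0\le\chi\le1$ and $\chi=1$ near the origin. Put $f''=\varphi*f$ and $f'=f-f''$. Then
$$\|\nabla f''\|_\infty+[f']_1+\sup_x\|f'\|_{2,x,1}\ls\e .$$
Define
$$\rho_0^n=1+\chi_n(\varphi_{1/n}*\rho_0-1),\qquad f_n=\chi_n(\varphi_{1/n}*f'),\qquad m_0^n=\dv f_n+\chi_n\dv f'' .$$
Averages of $\varphi_{1/n}*f'$ on balls of radius $r\le1$ are $\ls\e\log(2/r)$. Therefore $[f_n]_1\ls\e$. By Lemma \ref{heat}(i), $\|m_0^n\|_1\ls\e$. If $f$ has compact support, we use instead $m_0^n=\dv(\varphi_{1/n}*f)$.

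For small $\e_2$, Theorem \ref{main} provides strong solutions $(\rho_n,u_n)$ on $[0,1]$. All the estimates of Section \ref{s3} hold for them, with $\eta\ls\e$.

Fix $\omega=\omega_{x_0,2}$. By Lemma \ref{heat}(i) and dominated convergence, $e^{tA}m_0^n\to e^{tA}m_0$ in $L^2((0,1)\times\R^3,\omega\,dx\,dt)$. So Proposition \ref{kin} and \eqref{f3} give
\begin{equation}\label{tight}
\lim_{\tau\to0}\limsup_{n\to\infty}\Big(\int_0^\tau\!\!\int\omega\rho_n|u_n|^2+\int\omega|Y_n(\tau)|\Big)=0 .
\end{equation}

\noindent{\bf Step 2 - weak limits}. The functions $\rho_n^{\pm1}$ are bounded in $L^\infty(0,1;L^q_\loc)$, and $\rho_nu_n$ is bounded in $L^2(0,1;L^{15/8}_\loc)$. Passing to a subsequence, $\rho_n\to\rho$ in $C([0,1];L^q_\loc\text{-weak})$, and $\rho(0)=\rho_0$.

Fix $\tau>0$. By Proposition \ref{reg}, $u_n$ is bounded in $L^\infty(\tau,1;H^1_\loc)\cap L^2(\tau,1;W^{1,5}_\loc)$. Also $\partial_tu_n=\dot u_n-u_n\cdot\nabla u_n$ is bounded in $L^2(\tau,1;L^{3/2}_\loc)$. By the Aubin--Lions lemma and a diagonal argument, we may assume that $u_n\to u$ in $C([\tau,1];L^5_\loc)$ for every $\tau>0$.

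Let a bar denote a weak limit along a further subsequence. Since $\Delta F_n=\dv(\rho_n\dot u_n)$, the flux $F_n$ is bounded in $L^2(\tau,1;W^{1,15/8}_\loc)$. This space embeds compactly in $L^{q'}_\loc$ in the space variable. Hence $\rho_nF_n\rightharpoonup\rho\overline F$, that is,
\begin{equation}\label{flux}
\nu\big(\overline{\rho\dv u}-\rho\dv u\big)=\overline{\rho P}-\rho\overline P\ge0 .
\end{equation}
The last inequality holds because $P$ is an increasing function of $\rho$.

\smallskip
\noindent{\bf Step 3 - strong convergence of the density}. We have
$$\partial_t(\rho_n\log\rho_n)+\dv(u_n\rho_n\log\rho_n)=-\rho_n\dv u_n .$$
So $\rho_n\log\rho_n$ converges in $C([\tau,1];L^2_\loc\text{-weak})$. The limit $\rho$ solves the continuity equation. By the DiPerna--Lions lemma \cite{DL} it is a renormalized solution for $t>0$, so it satisfies the same identity. Put $d=\overline{\rho\log\rho}-\rho\log\rho\ge0$. By \eqref{flux},
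\begin{equation}\label{defect}
\partial_td+\dv(du)\le0\qquad\text{in }(0,1)\times\R^3 .
\end{equation}

We claim that $d$ vanishes initially. Let $0\le\zeta\in C_c^\infty$. Using \eqref{logJ}, the inequality $Z_n\ge0$ and \eqref{f1}, we get
\begin{align*}
\int\zeta\,(\rho_n\log\rho_n)(\tau)&\le\int\zeta(X_n(\tau,y))\,\rho_0^n\big(\log\rho_0^n+\nu^{-1}Y_n(\tau,y)\big)\,dy\\
&\le\int\zeta\rho_0^n\log\rho_0^n+C_\zeta\Big(\sqrt\tau+\int\omega|Y_n(\tau)|\Big).
\end{align*}
By \eqref{tight}, $\limsup_{\tau\to0}\int\zeta\,\overline{\rho\log\rho}(\tau)\le\int\zeta\rho_0\log\rho_0$. On the other hand $\rho(\tau)\rightharpoonup\rho_0$, so convexity gives $\liminf_{\tau\to0}\int\zeta(\rho\log\rho)(\tau)\ge\int\zeta\rho_0\log\rho_0$. Thus $\int\zeta d(\tau)\to0$.

Now choose $\zeta$ supported in $B(0,2)$ and equal to one on $[-\frac12,\frac12]^3$. For $j\in\mathbb Z^3$ put
$$\zeta_j=\zeta(\cdot-j),\qquad d_j=\operatorname*{ess\,sup}_{\tau<t<1}\int\zeta_jd(t).$$
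The numbers $d_j$ are bounded uniformly in $j$ and $\tau$. The bound \eqref{r4} passes to the limit $u$. So \eqref{defect} gives, for almost every $\tau$,
$$d_j\le\int\zeta_jd(\tau)+C\e\sum_{|i-j|\le4}d_i .$$
Multiply by $e^{-|j|}$ and sum. For small $\e_2$ we obtain
$$\sum_je^{-|j|}d_j\le2\sum_je^{-|j|}\int\zeta_jd(\tau).$$
The right side tends to zero with $\tau$. Hence $d=0$. By strict convexity, $\rho_n\to\rho$ in $L^1_\loc([0,1]\times\R^3)$, and so $\overline P=a\rho^\gamma$.

We can now pass to the limit in every term of the weak formulation on $(\tau,1)$. The contributions of $(0,\tau)$ tend to zero with $\tau$, after taking the upper limit in $n$, by \eqref{tight} and the bounds on $\rho_n^{\pm1}$. Also $m_0^n\to m_0$ as distributions. So $(\rho,u)$ is a weak solution on $[0,1]$. The bounds \eqref{est} follow by lower semicontinuity.

\smallskip
\noindent{\bf Step 4 - continuation}. Assume now that $\rho_0-1\in L^2$ and that $f$ is supported in $B(0,\ell-2)$. In this step, constants may depend on the data but not on $n$, and we drop the index $n$.

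Let $|x|\ge\ell$ and $r\le1$. Proposition \ref{kin} and Lemma \ref{heat}(i) give
$$\E(r^2,\omega_{x,2r})\ls e^{-1/(2r)}\|f\|_2^2+r^5\ls r^5 .$$
Hence $\alpha(x,r)\ls r$. By \eqref{r1},
$$\|u(t)\|_{6,x,\sqrt t}\ls1,\qquad\|\nabla u(t)\|_{2,x,\sqrt t}\ls t^{-1/2}.$$
Consider the energy density
$$\mathsf e=\tfrac12\rho|u|^2+\frac a{\gamma-1}\big(\rho^\gamma-1-\gamma(\rho-1)\big).$$
Let $\zeta$ be a smooth cutoff that vanishes on $B(0,\ell+1)$ and equals one outside $B(0,\ell+2)$. The local energy identity gives
$$\int\zeta\mathsf e(1)\le\int\zeta\mathsf e(0)+C\int_0^1\!\!\int_{\operatorname{supp}\nabla\zeta}\big(\rho|u|^3+(1+\rho^\gamma)|u|+|u||\nabla u|\big)\le C .$$
The energy in $B(0,\ell+2)$ at time $1$ is bounded by \eqref{est}. So the total energy at time $1$ is bounded uniformly in $n$, and the limit solution has finite energy at that time.

For $\gamma>3/2$, data of finite energy with density $1$ at infinity generate a global weak solution of \eqref{ns}; see \cite{L,FNP} and \cite[Chapter 7]{NS}. Start such a solution from $(\rho,\rho u)(1)$. Both pieces have density and momentum that are weakly continuous at $t=1$. They therefore join to a weak solution on $[0,\infty)$.
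\end{proof}

\end{document}
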